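\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\let\eps\varepsilon
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\0{\mathbf{0}}
\def\<{\langle}
\def\>{\rangle}

\title{The sharp threshold for polluted bootstrap percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In polluted bootstrap percolation on $\Z^2$, each site is initially infected with probability $p$ and permanently closed with probability $q$, and any other site becomes infected once it has two infected neighbours. Gravner and McDonald proved in 1997 that, as $p\to 0$, almost every site is eventually infected if $q/p^2$ is small, and almost none is if $q/p^2$ is large. We show that the change takes place at a single value of $q/p^2$, which we identify as the critical intensity of a continuum oriented percolation model. The proof uses droplets with a curved boundary, similar in shape to those introduced by Bollob\'as, Duminil-Copin, Morris and Smith for the Duarte model.
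\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine, up to a factor of $1+o(1)$, how much pollution is needed to stop two-neighbour bootstrap percolation on the square lattice. The order of magnitude was found in 1997 by Gravner and McDonald~\cite{GM}, who introduced the model. To our knowledge, it has been open since then whether the transition is sharp.

We state the result first, and describe earlier work in Section~\ref{sec:history}. Let each site of $\Z^2$, independently, be \emph{initially infected} with probability $p$, \emph{closed} with probability $q$, and \emph{empty} otherwise. Write $A$ for the set of initially infected sites and $C$ for the set of closed sites. Put $A_0:=A$ and
\[
A_{t+1}:=A_t\cup\big\{v\in\Z^2\setminus C \,:\, v\text{ has at least two neighbours in }A_t\big\}.
\]
The set of sites that are ever infected is $[A]_C:=\bigcup_{t\ge0}A_t$. Its density
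\[
\theta(p,q):=\P\big(\0\in[A]_C\big)
\]
is non-increasing in $q$, and we define the \emph{critical pollution density} by
\[
q_c(p):=\inf\big\{q \,:\, \theta(p,q)\le 1/2\big\}.
\]
Gravner and McDonald showed that $q_c(p)=\Theta(p^2)$. Our main result is as follows.

\begin{theorem}\label{thm:main}
There is a constant $12/5\le\lambda<\infty$ such that
\[
q_c(p)=\big(\lambda+o(1)\big)p^2
\]
as $p\to0$. More precisely, the following hold for every fixed $\eps>0$.
\begin{itemize}
\item[$(a)$] If $q\le(\lambda-\eps)p^2$, then $\theta(p,q)=1-o(1)$, and for small $p$ the set $[A]_C$ almost surely has an infinite component.
\item[$(b)$] If $q\ge(\lambda+\eps)p^2$, then $\theta(p,q)=(1+o(1))p$, and for small $p$ almost surely every component of $[A]_C$ is finite.
\end{itemize}
\end{theorem}

Here is where $\lambda$ comes from. A flat piece of the boundary of an infected region is stuck if the two lines of sites in front of it contain no site of $A$. Such a piece typically has length of order $1/p$. An infection coming from the south-west can therefore be held up by a staircase with steps of this size, provided that there is a closed site at each corner that points into the infection. When $q=ap^2$ and lengths are measured in units of $1/p$, these staircases become the paths of an oriented percolation model on a Poisson process of intensity $a$. The constant $\lambda$ is the critical intensity of that model (see Proposition~\ref{prop:lambda}). We do not have a closed formula for it.

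The difficulty is that this limit describes only small regions of the lattice, so long barriers must be assembled from short ones. In ordinary oriented percolation one can pass from either of two crossing paths to the other. For staircases only one of these two moves is legal, because the other creates a corner with no closed site to protect it. Consequently the usual construction, from paths that run along straight lines, breaks down.

We get around this with curved droplets, which also appear in the proof of the sharp threshold for the Duarte model, due to Bollob\'as, Duminil-Copin, Morris and Smith~\cite{BDMS}. They replaced the customary straight-sided droplets by a one-parameter family of droplets bounded by a logarithmic curve, and used convexity to control how two droplets combine. We use droplets of the same form, but to enclose healthy sites instead of infected ones. Convexity ensures that the boundaries of overlapping droplets cross in the legal way (Lemma~\ref{lem:chain}). Moreover, a straight barrier can be bent into a curved one at the cost of an arbitrarily small increase in $a$ (Proposition~\ref{prop:droplet}), and this is what makes the threshold sharp. Unlike in~\cite{BDMS}, only the strict convexity of the curve matters here.

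\subsection{Background and motivation}\label{sec:history}

Bootstrap percolation was introduced by Chalupa, Leath and Reich~\cite{CLR}. Without pollution, the two-neighbour process infects all of $\Z^2$ for every $p>0$, and the interesting question is how large a box is needed to see this happen. Aizenman and Lebowitz~\cite{AL} showed that the critical probability for an $n\times n$ box has order $1/\log n$, and Holroyd~\cite{Hol} found the sharp constant, $\pi^2/18$. Sharp thresholds have since been obtained for a number of other rules, including the $r$-neighbour rules in all dimensions~\cite{BBDM} and the Duarte rule~\cite{BDMS}.

In all of these models the infection spreads from rare seeds over very long distances, so one expects it to be sensitive to defects in the lattice. The theorem of Gravner and McDonald~\cite{GM} makes this precise.

\begin{theorem}\label{thm:GM}
There are constants $0<c_1<c_2<\infty$ such that, as $p\to0$, we have $\theta(p,q)\to1$ if $q<c_1p^2$ and $\theta(p,q)\to0$ if $q>c_2p^2$.
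\end{theorem}

Later work has concentrated on the scale of the transition for other rules. Gravner and Holroyd~\cite{GH} showed that in three or more dimensions a small density of closed sites does not stop the two-neighbour process, however small $p$ is. Gravner, Holroyd and Sivakoff~\cite{GHS} proved power-law bounds for the three-neighbour process on $\Z^3$ and its modified version. For the modified two-neighbour rule on $\Z^2$, Gravner, Holroyd, Lee and Sivakoff~\cite{GHLS} showed that the critical pollution density is $p^2(\log 1/p)^{-1+o(1)}$. None of these results locates a transition to within a factor of $1+o(1)$. Theorem~\ref{thm:main} says that the two constants in Theorem~\ref{thm:GM} can be taken arbitrarily close together.

Several ingredients of our proof have earlier sources. The use of barriers with closed sites at their corners to protect the origin goes back to~\cite{GM}. The edge speed, and its use to find nearly straight paths, are adapted from Durrett's account of oriented percolation~\cite{Dur}. The fact that a change of variable in one coordinate preserves monotone paths is familiar from the study of longest increasing subsequences; see~\cite{DZ}.

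In Section~\ref{sec:stairs} we define staircases and the constant $\lambda$, and compare the lattice with the continuum. The lower bound on $q_c$ is proved in Section~\ref{sec:lower}. Curved droplets are introduced in Section~\ref{sec:droplets}, and in Section~\ref{sec:shields} we use them to prove the upper bound. Section~\ref{sec:open} lists some open problems.

\section{Staircases and their scaling limit}\label{sec:stairs}

Throughout the paper, distances and diameters are measured in the $\ell^\infty$ norm, and neighbours and components refer to the nearest-neighbour graph on $\Z^2$. We write $x(z)$ and $y(z)$ for the coordinates of a point $z$.

\subsection{The continuum model}

A \emph{peg} is a point $z\in\R^2$ carrying six positive numbers $u_0,u_1,u_2,r_0,r_1,r_2$, called its \emph{marks}. A peg represents a closed site. The marks represent the distances to the first infected site, looking upwards in three columns and rightwards in three rows.

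\begin{definition}\label{def:stair}
A non-empty sequence of pegs $z_1,z_2,\dots$, with $z_k=(x_k,y_k)$, is a \emph{staircase} if each $z_k$ can be given a \emph{type} $(i_k,j_k)\in\{(0,0),(1,0),(0,1)\}$ so that, for every two consecutive pegs,
\begin{equation}\label{eq:stair}
\begin{aligned}
0&<x_{k+1}-x_k<\min\big\{r_{j_k}(z_k),\,r_{j_k+1}(z_k)\big\},\\
0&<y_k-y_{k+1}<\min\big\{u_{i_{k+1}}(z_{k+1}),\,u_{i_{k+1}+1}(z_{k+1})\big\}.
\end{aligned}
\end{equation}
A finite staircase $S=(z_1,\dots,z_n)$ has \emph{width} $w(S):=x_n-x_1$ and \emph{height} $h(S):=y_1-y_n$. Its \emph{bends} are the points $(x_{k+1},y_k)$.
\end{definition}

Staircases are finite unless we say otherwise. The three types reflect the fact that a closed site $c$ can protect a south-west corner at any of $c$, $c+(1,0)$ and $c+(0,1)$. Whatever the types, \eqref{eq:stair} implies that $x_{k+1}-x_k<r_1(z_k)$ and $y_k-y_{k+1}<u_1(z_{k+1})$.

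Let $\Pi_a$ be a Poisson process of pegs with intensity $a$, in which all marks are independent exponential variables of mean $1$. For $t>0$, let $X_t$ be the supremum of $0$ and the numbers $x_n+r_1(z_n)$, taken over all staircases $(z_1,\dots,z_n)$ of $\Pi_a$ that lie in the strip $\R\times[-t,0)$ and have $x_1\le0$.

\begin{lemma}\label{lem:speed}
For each $a>0$ there is a constant $\alpha(a)\in[0,\infty)$ such that $X_t/t\to\alpha(a)$ in probability as $t\to\infty$.
\end{lemma}

\begin{proof}
We sum $e^{(x_n+r_1(z_n))/2}$ over staircases, keeping only the conditions that the $y_k$ decrease and that $0<x_{k+1}-x_k<r_1(z_k)$. This gives
\[
\E\, e^{X_t/2}\le1+\sum_{n\ge1}\frac{(at)^n}{n!}\bigg(\int_{-\infty}^0e^{x/2}\,dx\bigg)\bigg(\int_0^\infty e^{r/2}e^{-r}\,dr\bigg)^n<\infty,
\]
so $X_t$ has finite mean.

Consider a staircase in $\R\times[-t-s,0)$ with $x_1\le 0$. If it has a peg below the line $y=-t$, then the first such peg has $x$-coordinate at most $X_t$. Hence $X_{t+s}\le X_t+X'$, where $X'$ is defined like $X_s$ but with the origin moved to $(X_t,-t)$. Given the pegs in the upper strip, $X'$ has the law of $X_s$. Thus $\E X_t$ is subadditive and non-decreasing, and $\E X_t/t$ converges to its infimum, which we call $\alpha=\alpha(a)$.

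By the same argument, $X_t$ is bounded by a sum of $\lceil t/s\rceil$ independent copies of $X_s$. The law of large numbers in $L^1$ now gives
\[
\limsup_{t\to\infty}\E\big(X_t/t-\alpha\big)^+\le\E X_s/s-\alpha,
\]
and the right-hand side tends to $0$ as $s\to\infty$. Since $\E(X_t/t-\alpha)\ge0$, it follows that $\E|X_t/t-\alpha|\to0$.
\end{proof}

The function $\alpha$ is non-decreasing, and the constant in Theorem~\ref{thm:main} is
\[
\lambda:=\inf\big\{a>0\,:\,\alpha(a)>0\big\}.
\]
We show in Proposition~\ref{prop:lambda} that it is positive and finite. The next lemma implies that there are no long staircases when $a<\lambda$.

\begin{lemma}\label{lem:cone}
Fix $a,K,\eta>0$, and write $\alpha=\alpha(a)$. With high probability as $T\to\infty$, every staircase $S$ of $\Pi_a$ in $[-KT,KT]^2$ satisfies
\[
w(S)\le\alpha h(S)+\eta T\qquad\text{and}\qquad h(S)\le\alpha w(S)+\eta T.
\]
\end{lemma}

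\begin{proof}
Let $\delta>0$ be small. Consider the points $(x_0,y_0)\in\delta T\Z^2$ within distance $(K+1)T$ of the origin, and the positive multiples $t\le(2K+1)T$ of $\delta T$. There are boundedly many choices, so by Lemma~\ref{lem:speed}, with high probability the copy of $X_t$ with origin $(x_0,y_0)$ is at most $\alpha t+\delta T$ for all of them. Given $S$, we can choose $x_0\in[x_1,x_1+\delta T)$, $y_0\in(y_1,y_1+\delta T]$ and $t\le h(S)+2\delta T$ with $y_n\ge y_0-t$. Then $w(S)\le\alpha h(S)+2(\alpha+1)\delta T$, which gives the first inequality.

The second follows by symmetry. Indeed, exchanging the two coordinates, exchanging each $u_i$ with $r_i$, and reversing the order of the pegs takes staircases to staircases.
\end{proof}

\subsection{Staircases in the lattice}

From now on $p$ is sufficiently small, and
\[
L:=20\big\lceil p^{-1}(\log1/p)^2\big\rceil\qquad\text{and}\qquad m:=\big\lceil p^{-1/5}\big\rceil.
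\]
Implicit constants may depend on any fixed parameter, but not on $p$. We regard each closed site $c=(x,y)$ as a peg, with marks
\begin{align*}
u_i(c)&:=\min\big\{s\ge1:(x+i,y+s)\in A\big\},\\
r_j(c)&:=\min\big\{s\ge1:(x+s,y+j)\in A\big\}.
\end{align*}
Whether a given sequence of closed sites is a staircase depends only on the sites within distance $2$ of its bounding box.

\begin{definition}\label{def:generic}
A set $\Lambda\subset\Z^2$ is \emph{generic} if the following conditions hold.
\begin{itemize}
\item[(G1)] Distinct closed sites of $\Lambda$ differ by more than $m$ in each coordinate.
\item[(G2)] If $c,c'\in\Lambda$ are closed (and possibly equal), then no site of $A$ is within distance $m$ of $\big(x(c'),y(c)\big)$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:coupling}
Fix $a,K>0$, and let $q=ap^2$ and $\Lambda=[-KL,KL]^2\cap\Z^2$. There is a coupling of $(A,C)$ with $\Pi_a$ under which the following hold with high probability as $p\to0$. The set $\Lambda$ is generic; the map $z\mapsto\lfloor z/p\rfloor$ is a bijection from the pegs that it sends into $\Lambda$ to $C\cap\Lambda$; and a sequence of these pegs is a staircase if and only if its image is.
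\end{lemma}

\begin{proof}
Put $T:=pL=\Theta\big((\log1/p)^2\big)$. Each site is the image of a Poisson number of pegs, with mean $q$, so we can obtain the bijection except with probability $O(|\Lambda|q^2)=o(1)$. With high probability $|C\cap\Lambda|\le T^3$. Also, the expected number of pairs that violate (G1) is $O(q^2L^3m)=o(1)$. Condition on the positions of the pegs and on $C\cap\Lambda$, and assume that these three events hold. The remaining sites belong to $A$ independently, each with probability $1-e^{-p}+O(p^2)$. In particular, (G2) fails with probability $O(T^6m^2p)=o(1)$.

Each mark of a site of $C\cap\Lambda$ is read from a ray of sites. By (G1), these rays avoid $C\cap\Lambda$, and parallel rays are disjoint. Perpendicular rays share at most one site. We can therefore couple the indicators of $A$ on the first $L$ sites of the rays with independent sequences of $\mathrm{Bernoulli}(1-e^{-p})$ variables, with failure probability $O(T^3Lp^2+T^6p)=o(1)$. The first success in such a sequence has the law of $\lceil u/p\rceil$, where $u$ is exponential with mean $1$, and it exceeds $L$ with probability $e^{-T}$. So we may arrange that, with high probability, every mark $u$ of a peg corresponds to the mark $\lceil u/p\rceil$ of its image.

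By (G1), rounding preserves the order of the coordinates. Hence an inequality in~\eqref{eq:stair} can be changed by rounding only if a mark of some peg is within $2p$ of a difference of coordinates of two pegs. This has probability $O(T^9p)=o(1)$.
\end{proof}

\subsection{Two standard tools}

An \emph{oriented path} in $\Z^2$ is a sequence of vertices $(n,k_n)$, indexed by consecutive integers $n$, with $|k_{n+1}-k_n|=1$. For independent vertices, the following lemma is the Peierls argument (see~\cite[Section~10]{Dur} for the oriented case). The general case then follows from the domination theorem of Liggett, Schonmann and Stacey~\cite{LSS}.

\begin{lemma}\label{lem:perc}
Fix $\ell\ge1$. Suppose that each vertex of $\Z^2$ is good with probability at least $1-\eps$ and bad otherwise, and that the states in any two sets at distance more than $\ell$ are independent. If $\eps$ is sufficiently small, then the following hold.
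\begin{itemize}
\item[$(a)$] Almost surely there is an infinite good component and no infinite bad component. The origin is in an infinite good component with probability tending to $1$ as $\eps\to0$.
\item[$(b)$] With positive probability there is an infinite good oriented path. For integers $N,W\ge1$, the probability that no good oriented path crosses $[-N,N]\times[-W,W]$ from left to right is $O(Ne^{-W})$.
\end{itemize}
\end{lemma}

We write $\<B\>:=[B]_\emptyset$ for the closure of $B$ when there are no closed sites. The next lemma collects well-known facts from~\cite{AL,Hol}.

\begin{lemma}\label{lem:AL}
Let $B\subset\Z^2$ be finite. Every component $Q$ of $\<B\>$ is a rectangle with $Q=\<B\cap Q\>$, and each side of $Q$ contains a site of $B$. If a side of $Q$ has at least $k$ sites, then some square of $2k\times2k$ sites contains at least $k/2$ sites of $B$.
\end{lemma}

\section{The lower bound}\label{sec:lower}

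In this section we show that only long staircases can stop a large infected square from growing. This gives the following proposition.

\begin{prop}\label{prop:lower}
Fix $0<a<\lambda$ and let $q=ap^2$. Then $\theta(p,q)\to1$ as $p\to0$, and for small $p$ the set $[A]_C$ almost surely has an infinite component.
\end{prop}

Put $s:=L/20$, and let $B_k:=[-kL,kL]^2\cap\Z^2$. We say that the origin is \emph{good} if:
\begin{itemize}
\item $B_5$ is generic;
\item every horizontal or vertical run of $s$ sites in $B_5$ contains a site of $A$;
\item in each of the four configurations obtained from $(A,C)$ by the maps $(x,y)\mapsto(\pm x,\pm y)$, every staircase in $B_5$ has width and height at most $s$.
\end{itemize}

For the next two lemmas, suppose that the origin is good. Fix a set $F$ with $A\subset F\subset\Z^2\setminus C$, and call the sites outside $F\cup C$ \emph{healthy}. We assume that no healthy site has two neighbours in $F$.

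\begin{lemma}\label{lem:corner}
Let $B_1\subset R\subset B_4$ be a rectangle. If every healthy site of $R$ is within distance $4s$ of a corner of $R$, then every healthy site of $R$ is within distance $2s$ of a corner of $R$.
\end{lemma}

\begin{proof}
By symmetry it is enough to consider the north-east corner $(X,Y)$. Let $H$ be the set of healthy sites of $R$ within distance $4s$ of it, and assume that $H\neq\emptyset$. List the minimal elements of $H$ in the coordinatewise order as $v_k=(x_k,y_k)$, with $x_1<\dots<x_n$ and $y_1>\dots>y_n$. Put $x_{n+1}:=X+1$ and $y_0:=Y+1$. By minimality and the hypothesis, none of the sites
\begin{equation}\label{eq:outside}
(x,y_k-1)\ \text{ with }x_k\le x<x_{k+1},\qquad(x_k-1,y)\ \text{ with }y_k\le y<y_{k-1}
\end{equation}
is healthy. In particular, this applies to the west and south neighbours of $v_k$. They are not both in $F$, and by (G1) they are not both closed. So one of them, say $c_k$, is closed, and the other is in $F$.

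We claim that
\begin{equation}\label{eq:clear}
\begin{aligned}
(x,y_k),\,(x,y_k+1)&\notin F&&\text{for }x_k\le x<x_{k+1},\\
(x_k,y),\,(x_k+1,y)&\notin F&&\text{for }y_k\le y<y_{k-1}.
\end{aligned}
\end{equation}
Suppose that $(x,y_k)$ is healthy and has its west or south neighbour in $F$, as is the case when $x=x_k$. Then its north and east neighbours are not in $F$. By (G1), applied with $c_k$, neither $(x+1,y_k)$ nor $(x+1,y_k-1)$ is closed. So the first of these sites is healthy, and if $x+1<x_{k+1}$ then the second is in $F$, by~\eqref{eq:outside}. The first line of~\eqref{eq:clear} follows by induction on $x$, and the second is proved in the same way.

Next we show that $c_1,\dots,c_n$, with repetitions removed, is a staircase. If a site $c$ appears only once, as $c_k$, then give it type $v_k-c$. Otherwise $c=c_k=c_{k+1}$, where $v_k=c+(0,1)$ and $v_{k+1}=c+(1,0)$, and we give it type $(0,0)$. Now let $c=c_k$ and $c'=c_{k+1}$ be distinct, with types $(i,j)$ and $(i',j')$. In every case
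\[
y_k=y(c)+j\qquad\text{and}\qquad x_{k+1}=x(c')+i'.
\]
We have $x(c')\ge x_{k+1}-1\ge x(c)$ and $y(c)\ge y_k-1\ge y(c')$, so $x(c')>x(c)$ and $y(c)>y(c')$ by (G1). To verify~\eqref{eq:stair}, we must check that $A$ avoids the rows $y_k$ and $y_k+1$ for $x(c)<x\le x(c')$, and the columns $x_{k+1}$ and $x_{k+1}+1$ for $y(c')<y\le y(c)$. This follows from~\eqref{eq:clear}, except possibly when $x=x(c')$ or $y=y(c)$, and those cases are covered by (G2).

Since the origin is good, we deduce that $x(c_n)-x(c_1)\le s$. By~\eqref{eq:clear}, the run from $v_n$ to $(X,y_n)$ avoids $A$, so $X+1-x_n<s$. Therefore
\[
x_1\ge x(c_1)\ge x(c_n)-s\ge x_n-1-s>X-2s.
\]
Similarly $y_n>Y-2s$. Hence all of $H$ is within distance $2s$ of $(X,Y)$.
\end{proof}

\begin{lemma}\label{lem:grow}
If $B_1$ contains no healthy site, then neither does $B_3$.
\end{lemma}

\begin{proof}
Call a rectangle \emph{nearly full} if each of its healthy sites is within distance $2s$ of one of its corners. It suffices to show that $B_4$ is nearly full. We build $B_4$ from $B_1$ one row or column at a time. So suppose that $R\supset B_1$ is nearly full, and, without loss of generality, that $R'\subset B_4$ is obtained by adding a row on top of $R$.

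Suppose that the new row has a healthy site $v$ at distance more than $4s$ from both of its ends. Let $J$ be the maximal horizontal run of sites outside $F$ that contains $v$. Then $|J|<s$, so the sites directly below $J$ are not healthy. Also $J\neq\{v\}$, since $v$ does not have two neighbours in $F$. Each of the two end sites of $J$ has a horizontal neighbour in $F$, so either it or the site below it is closed. This contradicts (G1).

Thus every healthy site of $R'$ is within distance $4s$ of a corner of $R'$, and so $R'$ is nearly full by Lemma~\ref{lem:corner}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Choose $a<a'<\lambda$, and let $p'<p$ satisfy $q=a'(p')^2$. We generate the configuration in two rounds. First sample $(A',C)$ with parameters $(p',q)$. Then obtain $A$ from $A'$ by adding each empty site independently with probability $(p-p')/(1-p'-q)$. In this proof, $L$, $m$ and goodness are defined in terms of $p'$ and $(A',C)$.

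Call $v\in\Z^2$ good if the origin is good after the configuration is translated by $-Lv$. Since $\alpha(a')=0$ and $L^2(1-p')^s\to0$, Lemmas~\ref{lem:cone} and~\ref{lem:coupling} show that this has probability $1-o(1)$. It depends only on the sites in $Lv+B_6$. By Lemma~\ref{lem:perc}, there is almost surely an infinite good component, and with high probability the origin lies in one.

Let $\Gamma$ be such a component. Almost surely there is some $v\in\Gamma$ for which every empty site of $Lv+B_1$ is added in the second round. We now apply Lemma~\ref{lem:grow} repeatedly, with $F=[A]_C$, and conclude that $(Lv+B_1)\setminus C\subset[A]_C$ for every $v\in\Gamma$. By (G1), the union of these sets is connected. Since the origin is closed with probability $o(1)$, both claims follow.
\end{proof}

\section{Curved droplets}\label{sec:droplets}

We now turn to the case $a>\lambda$. Our aim is to find a local event that has high probability, and whose translates can be combined into staircases of any length.

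Let $g\colon[0,1]\to\R$. We say that a staircase \emph{$\eta$-follows $g$ at scale $T$} if each of its pegs $(x,y)$ satisfies
\[
0\le x\le T\qquad\text{and}\qquad|y-Tg(x/T)|\le\eta T,
\]
and every closed subinterval of $[0,T]$ of length $\eta T$ contains the $x$-coordinate of one of its pegs.

\begin{definition}\label{def:droplet}
Given $\alpha,\beta>0$, let
\[
f(t):=\frac1\beta\log(1+\beta t)\qquad\text{and}\qquad g(x):=-f(x/\alpha).
\]
The \emph{droplet} of size $T$ with \emph{source} $o\in\R^2$ is the set
\[
o+\big\{(x,y)\in\R^2\,:\,0\le x\le T,\ Tg(x/T)\le y\le0\big\}.
\]
It is \emph{$\eta$-sealed} if there is a staircase $S$ such that $S-o$ $\eta$-follows $g$ at scale $T$.
\end{definition}

Up to scaling, a droplet is the lower half of a Duarte region in the sense of~\cite{BDMS}.

\begin{prop}\label{prop:droplet}
For every $a>\lambda$ there exist $\alpha,\beta>0$ such that, for every $\eta>0$, the droplet of size $T$ with source $\0$ is $\eta$-sealed in $\Pi_a$ with high probability as $T\to\infty$.
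\end{prop}

We first find a straight staircase, and then bend it.

\begin{lemma}\label{lem:straight}
Suppose that $\alpha=\alpha(b)>0$, and let $\eta>0$. With high probability as $T\to\infty$, there is a staircase of $\Pi_b$ in $\R\times[-T/\alpha,0)$ that $\eta$-follows $x\mapsto-x/\alpha$ at scale $T$.
\end{lemma}

\begin{proof}
Let $\delta>0$ be small. With high probability, $|X_{T/\alpha}-T|\le\delta T$, and the conclusion of Lemma~\ref{lem:cone} holds with $K=2+1/\alpha$ and error $\delta T$. We may also assume that no peg $z$ in the strip has $r_1(z)>\delta T$ and $[x(z),x(z)+r_1(z)]\cap[0,2T]\neq\emptyset$, since the expected number of such pegs is $O(T^2e^{-\delta T})$.

Take a staircase in the strip with $x_1\le0$ and $x_n+r_1(z_n)\ge(1-2\delta)T$. Discard initial pegs until $z_1$ is the only peg with $x\le0$. Then $r_1(z_k)\le\delta T$ for every $k$, so
\[
x_1\ge-\delta T,\qquad x_{k+1}-x_k\le\delta T\qquad\text{and}\qquad(1-3\delta)T\le x_n\le2T.
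\]
Applying Lemma~\ref{lem:cone} to $(z_1,\dots,z_k)$ and to $(z_k,\dots,z_n)$, we obtain
\[
x_k\le-\alpha y_k+\delta T\qquad\text{and}\qquad(1-3\delta)T-x_k\le\alpha y_k+T+\delta T.
\]
Hence $|y_k+x_k/\alpha|\le4\delta T/\alpha$ for every $k$. If $\delta$ is small enough, then the pegs with $0\le x_k\le T$ form the required staircase.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:droplet}]
Choose $\lambda<b<a$, let $\alpha:=\alpha(b)>0$, and define $\beta>0$ by $b(1+\beta/\alpha)=a$. Move each peg of $\Pi_b$ in the strip $\R\times[-T/\alpha,0)$ by the map
\[
(x,y)\mapsto\big(x,-Tf(-y/T)\big),
\]
leaving its marks unchanged. The image is a marked Poisson process, whose intensity at the image of $(x,y)$ is
\[
\frac{b}{f'(-y/T)}=b\big(1+\beta|y|/T\big)\le a.
\]
We can therefore complete it to a copy of $\Pi_a$ by adding independent pegs.

Since $0<f'\le1$, the map preserves the order of the $y$-coordinates and does not increase their differences. So it takes staircases to staircases. For the same reason,
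\[
\big|{-T}f(-y/T)-Tg(x/T)\big|\le|y+x/\alpha|
\]
whenever $0\le x\le T$. Thus the image of the staircase given by Lemma~\ref{lem:straight} $\eta$-follows $g$ at scale $T$.
\end{proof}

The next two lemmas are deterministic, and apply equally in the continuum and in the lattice. The \emph{profile} of a staircase $S=(z_1,\dots,z_n)$ is the step function on $[x_1,x_n]$ defined by $H_S(x):=y_k$, where $k$ is maximal such that $x_k\le x$.

\begin{lemma}\label{lem:splice}
Let $S$ and $S'$ be staircases whose profiles are defined on $[x',x'']$, and suppose that
\[
H_S(x')\le H_{S'}(x')\qquad\text{and}\qquad H_S(x'')>H_{S'}(x'').
\]
Then $S'$ has a peg with $x$-coordinate $\xi\in(x',x'']$ such that the pegs of $S$ with $x<\xi$, followed by the pegs of $S'$ with $x\ge\xi$, form a staircase.
\end{lemma}

\begin{proof}
Let $\xi$ be the least point of $[x',x'']$ at which $H_{S'}<H_S$. Then $\xi>x'$, and
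\begin{equation}\label{eq:splice}
H_{S'}(\xi)<H_S(\xi)\le H_S(\xi-)\le H_{S'}(\xi-).
\end{equation}
So $S'$ has a peg $z'$, which is not its first, with $x(z')=\xi$. Let $z$ be the last peg of $S$ with $x(z)<\xi$. Its successor in $S$ has $x$-coordinate at least $\xi$. Hence the horizontal step from $z$ to $z'$ is positive and no longer than the horizontal step out of $z$ in $S$. By~\eqref{eq:splice}, the vertical step from $z$ to $z'$ is positive and no longer than the vertical step into $z'$ in $S'$. Thus~\eqref{eq:stair} holds if every peg keeps its type.
\end{proof}

This is where curvature is used. Since $g$ is decreasing and strictly convex, there are constants $\sigma,\gamma>0$ with
\begin{equation}\label{eq:convex}
g(1/4)-g(1/2)=\sigma+2\gamma\qquad\text{and}\qquad g(1/2)-g(3/4)=\sigma-2\gamma.
\end{equation}
Fix $0<\eta\le1/4$ such that $(1+1/\alpha)\eta<\gamma/2$. Given $o\in\R^2$ and $T>0$, let $D(n,k)$ be the droplet of size $T$ with source
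\begin{equation}\label{eq:sources}
o+T\big(n/4,\,-\sigma n+\gamma k\big).
\end{equation}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.15]
\foreach \i/\j in {0/0,1/1,2/0,3/1,4/2}
  \draw[domain=0:4,samples=50,smooth] plot ({\x+\i},{-0.9*ln(1+2*\x)-0.38*\i+0.04*\j});
\node at (1.3,-2.6) {infected};
\node at (6,-1.2) {healthy};
\end{tikzpicture}
\caption{The curved sides of the droplets along an oriented path. Each starts above the previous one and then passes below it, so their lower envelope is a legal barrier.}
\end{figure}

\begin{lemma}\label{lem:chain}
Let $(n,k_n)_{n\ge n_0}$ be a finite or infinite oriented path, and suppose that each droplet $D(n,k_n)$ is $\eta$-sealed by a staircase $S_n$. Then there is a staircase made up of a non-empty run of consecutive pegs from each $S_n$, in order.
\end{lemma}

\begin{proof}
We may assume that $o=\0$. Since $g$ is $(1/\alpha)$-Lipschitz, a staircase $S$ that $\eta$-follows $g$ has its profile defined on $[T/4,3T/4]$, and there
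\[
|H_S(x)-Tg(x/T)|\le(1+1/\alpha)\eta T<\gamma T/2.
\]
Put $\xi_n:=T(n+2)/4$. The source of $D(n+1,k_{n+1})$ is lower than that of $D(n,k_n)$ by $\sigma'T$, where $\sigma'=\sigma\pm\gamma$. So~\eqref{eq:convex} gives
\begin{align*}
H_{S_{n+1}}(\xi_n)-H_{S_n}(\xi_n)&>T\big(g(1/4)-g(1/2)-\sigma'-\gamma\big)\ge0,\\
H_{S_{n+1}}(\xi_{n+1})-H_{S_n}(\xi_{n+1})&<T\big(g(1/2)-g(3/4)-\sigma'+\gamma\big)\le0.
\end{align*}
Start with $S_{n_0}$. Suppose that the staircase built so far ends with a final segment of $S_n$, and that this segment begins at a peg with $x\le\xi_n$. Its profile then agrees with that of $S_n$ on $[\xi_n,\xi_{n+1}]$, so Lemma~\ref{lem:splice} joins it to $S_{n+1}$. This does not change the pegs with $x\le\xi_n$, and the new final segment begins at a peg with $x\le\xi_{n+1}$. The lemma follows by induction.
\end{proof}

As a first application, we identify $\lambda$ as a percolation threshold.

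\begin{prop}\label{prop:lambda}
If $a<\lambda$, then almost surely $\Pi_a$ has no infinite staircase. If $a>\lambda$, then it has one with positive probability. Moreover, $12/5\le\lambda<\infty$.
\end{prop}

\begin{proof}
Let $a<\lambda$ and fix $M>0$. A step from a peg in $[-T,T]^2$ to a peg outside $[-2T,2T]^2$ requires either a peg in $[-T,T]^2$ with $r_1>T$, or a peg $(x,y)$ with $|x|\le2T$, $y<-2T$ and $u_1>|y|-T$. With high probability there is no such peg. In that case, an infinite staircase starting in $[-M,M]^2$ contains a staircase in $[-2T,2T]^2$ of width or height at least $T-M$. Since $\alpha(a)=0$, this has probability $o(1)$ by Lemma~\ref{lem:cone}. The first claim follows on letting $T\to\infty$.

If $a>\lambda$, call $(n,k)$ good when $D(n,k)$ is $\eta$-sealed. The range of dependence of these events is bounded independently of $T$. So the second claim follows from Proposition~\ref{prop:droplet} and Lemmas~\ref{lem:perc} and~\ref{lem:chain}.

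For the lower bound on $\lambda$, write $U_i=\min\{u_i,u_{i+1}\}$ and $R_j=\min\{r_j,r_{j+1}\}$. The set of pairs (vertical step in, horizontal step out) permitted at a peg has area
\[
U_0R_0+(U_1-U_0)^+R_0+U_0(R_1-R_0)^+.
\]
Since $\E U_0=1/2$ and $\E(U_1-U_0)^+=1/2-1/3=1/6$, the expected area is $5/12$. The expected number of staircases with $n+2$ pegs that start in a given unit square is therefore at most $a^2(5a/12)^n$. So there is no infinite staircase if $a<12/5$.

Finally, call $v\in\Z^2$ open if $v+(0,1)^2$ contains a peg whose marks all exceed $3$. A path of open vertices with steps $(1,-2)$ and $(2,-1)$ gives a staircase. For large $a$ there is an infinite such path with positive probability, by comparison with oriented site percolation. Hence $\lambda<\infty$.
\end{proof}

\section{Walls, shields, and the proof of Theorem~\ref{thm:main}}\label{sec:shields}

In this section we surround the origin by four long staircases, and then close the few sites at which they fail to fit together. The result will be a set of the following kind.

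\begin{definition}\label{def:shield}
A finite set $V\subset\Z^2$ is a \emph{shield} if:
\begin{itemize}
\item[(S1)] every component of $\<A\cap V\>$ has diameter at most $m/4$;
\item[(S2)] every empty site of $V$ with a neighbour outside $V$ has no neighbour in $\<A\cap V\>$, and at most one neighbour outside $V\cup C$.
\end{itemize}
\end{definition}

\begin{obs}\label{obs:shield}
If $V$ is a shield, then $[A]_C\cap V\subset\<A\cap V\>$.
\end{obs}

\begin{proof}
If not, consider a site of $V\setminus\<A\cap V\>$ that is infected at the earliest possible time. It is empty, and it has two previously infected neighbours, each of which is in $\<A\cap V\>$ or outside $V\cup C$. They cannot both be in $\<A\cap V\>$, and (S2) rules out the other cases.
\end{proof}

Fix $a>a'>\lambda$. Let $\alpha$ and $\beta$ be given by Proposition~\ref{prop:droplet} for the intensity $a'$, and let $\sigma$, $\gamma$ and $\eta$ be as in Lemma~\ref{lem:chain}. Put
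\[
\mu:=4\sigma,\qquad\|(x,y)\|:=\mu|x|+|y|,\qquad d:=p^{-2}\qquad\text{and}\qquad\rho_0:=p^{-40},
\]
and write $\Diamond(\rho):=\{v\in\Z^2:\|v\|\le\rho\}$.

\begin{prop}\label{prop:shield}
Let $q=ap^2$. With probability at least $1-p^2$, there is a shield $V$ with $\Diamond(\rho_0)\subset V\subset\Diamond(2\rho_0)$.
\end{prop}

Let $\rho_0\le\rho\le3\rho_0/2$. A staircase of closed sites is a \emph{wall at distance $\rho$} if:
\begin{itemize}
\item every two consecutive pegs form a generic set;
\item all of its pegs and bends satisfy $|\mu x+y+\rho|\le d$;
\item its first peg has $\mu x\le-3\rho$, and its last peg has $y\le-3\rho$.
\end{itemize}

\begin{lemma}\label{lem:wall}
Let $q=a'p^2$. For each $\rho_0\le\rho\le3\rho_0/2$, there is a wall at distance $\rho$ with probability at least $1-\exp(-p^{-1/3})$.
\end{lemma}

\begin{proof}
Define the droplets $D(n,k)$ by~\eqref{eq:sources}, with size $L$ and with $o=(0,-\rho)$. Choose a constant $K$ such that any staircase that $\eta$-seals $D(n,k)$ or $D(n+1,k\pm1)$ lies within distance $KL$ of the source of $D(n,k)$. Call $(n,k)$ good if $D(n,k)$ is $\eta$-sealed by a staircase of closed sites, and the set of sites within distance $KL$ of its source is generic.

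Apply Proposition~\ref{prop:droplet} with $T=pL$ and with $\eta/2$ in place of $\eta$, which leaves room for rounding the pegs and the source. Together with Lemma~\ref{lem:coupling}, this shows that $(n,k)$ is good with probability $1-o(1)$, uniformly in $n$, $k$ and $\rho$. The range of dependence is bounded independently of $p$.

Let $N:=\lceil20\rho/(\mu L)\rceil$ and $W:=\lceil p^{-1/2}\rceil$. By Lemma~\ref{lem:perc}, a good oriented path crosses $[-N,N]\times[-W,W]$ with probability at least $1-\exp(-p^{-1/3})$. We claim that the staircase obtained from this path by Lemma~\ref{lem:chain} is a wall. Consecutive pegs form a generic set by the choice of $K$. The source of $D(n,k)$ satisfies $\mu x+y+\rho=\gamma Lk$, so all pegs and bends have $|\mu x+y+\rho|=O(LW)\le d$. Finally, the first peg has $\mu x\le-5\rho+\mu L$, and the last has $\mu x\ge5\rho$ and hence $y\le-3\rho$.
\end{proof}

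Given a wall $c_1,\dots,c_n$ with types $(i_k,j_k)$, put $(x_k,y_k):=c_k+(i_k,j_k)$. The \emph{region behind the wall} is
\[
P:=\bigcup_{k=1}^n\big\{(x,y)\in\Z^2\,:\,x\ge x_k,\ y\ge y_k\big\}.
\]
By (G1), the $x_k$ increase and the $y_k$ decrease, in steps of at least $m$. The conditions on the pegs and bends give
\begin{equation}\label{eq:sandwich}
\big\{(x,y)\in\Diamond(2\rho):\mu x+y\ge-\rho+2d\big\}\subset P\subset\big\{(x,y):\mu x+y\ge-\rho-d\big\}.
\end{equation}
To see the first inclusion, take $k$ maximal with $x_k\le x$. If $k=n$, then $y\ge-2\rho\ge y_n$. Otherwise $y>-\rho+2d-\mu x_{k+1}\ge y_k$.

\begin{lemma}\label{lem:onewall}
Let $P$ be the region behind a wall at distance $\rho$. Let $B\subset A\cap P$ be finite, and suppose that every component of $\<B\>$ has diameter at most $m/4$. If $v\in P\cap\Diamond(2\rho)$ is empty and has a neighbour outside $P$, then $v$ has no neighbour in $\<B\>$, and at most one neighbour outside $P\cup C$.
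\end{lemma}

\begin{proof}
Only the west and south neighbours of $v$ can lie outside $P$. If both do, then $v=(x_k,y_k)$ for some $k$. Since $v$ is not closed, $c_k$ is one of these two neighbours. This proves the second assertion.

For the first, assume that the south neighbour of $v$ is outside $P$; the other case is the same with the coordinates exchanged. Then $v=(x,y_k)$ with $x_k\le x<x_{k+1}$, where $k<n$ because $y_n<-2\rho$. Suppose that $v$ has a neighbour in a component $Q$ of $\<B\>$. By Lemma~\ref{lem:AL}, the bottom side of $Q$ contains a site $v'=(x',y')\in A\cap P$. This site has $y'\le y_k+1$, and is within distance $m/4+1$ of $v$.

If $x'\ge x_{k+1}$, then $v'$ is within distance $m$ of the bend $\big(x(c_{k+1}),y(c_k)\big)$, which contradicts (G2). If $x'<x_{k+1}$, then $v'\in P$ and $y'\le y_k+1$ force $x'\ge x_k$ and $y'\in\{y_k,y_k+1\}$. Thus $x(c_k)\le x'\le x(c_{k+1})$. This contradicts (G2) if $x'=x(c_k)$, and contradicts~\eqref{eq:stair} otherwise.
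\end{proof}

Let us say that the configuration is \emph{walled at distance $\rho$} if each of its four images under $(x,y)\mapsto(\pm x,\pm y)$ contains a wall at distance $\rho$. We say that $A$ is \emph{sparse} if every component of $\<A\cap\Diamond(2\rho_0)\>$ has diameter at most $m/4$.

\begin{lemma}\label{lem:fourwalls}
Suppose that $A$ is sparse and that the configuration is walled at distance $\rho$. Then there are sets
\[
\Diamond(\rho-3d)\subset V\subset\Diamond(\rho+d)\qquad\text{and}\qquad Z\subset V\setminus\Diamond(\rho-3d),
\]
with $|Z|\le12$, such that \textup{(S1)} holds, and \textup{(S2)} holds at every site outside $Z$.
\end{lemma}

\begin{proof}
Take the regions behind the four walls and reflect them back. Call the resulting sets $P_{SW}$, $P_{SE}$, $P_{NW}$ and $P_{NE}$, according to the side of $\Diamond(\rho)$ along which the wall runs, and let $V_0$ be their intersection. Every row and every column of $V_0$ is an interval. By~\eqref{eq:sandwich},
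\[
\Diamond(\rho-2d)\subset V_0\subset\Diamond(\rho+d).
\]
Let $Y$ be the set of sites of $V_0$ that are alone in their row or in their column, and put $V:=V_0\setminus Y$. Let $Z$ consist of the sites of $V$ that are adjacent to $Y$, together with those that are end sites of the top row, bottom row, leftmost column or rightmost column of $V_0$. All sites of $Y\cup Z$ are within distance $2$ of the complement of $V_0$. This gives the stated inclusions, and (S1) holds because $A$ is sparse.

To show that $|Z|\le12$, we check that at most four sites of $V$ are adjacent to $Y$. A row with $|y|\le\rho-3d$ contains more than one site of $V_0$. In the rows with $y<-\rho+3d$, the set $V_0$ coincides with $P_{SW}\cap P_{SE}$, by~\eqref{eq:sandwich}, and the latter set is closed under moving upwards. So the rows in this range with exactly one site form a single vertical run at the bottom of $V_0$, and only the site just above this run can be adjacent to it in $V$. The same argument applies at the top, left and right.

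Now let $v\in V\setminus Z$ be empty and have a neighbour outside $V$. Every such neighbour is outside $V_0$, and hence outside one of the four regions. By Lemma~\ref{lem:onewall}, $v$ has no neighbour in $\<A\cap V\>$. Since $v\notin Y$, it has at most one horizontal and at most one vertical neighbour outside $V_0$. It remains to show that if it has one of each, then one of them is closed.

By symmetry, we may assume that these are the west neighbour $v_W$ and the south neighbour $v_S$. Then $v_W$ is outside $P_{SW}$ or $P_{NW}$, and $v_S$ is outside $P_{SW}$ or $P_{SE}$. There are four cases.
\begin{itemize}
\item If both are outside $P_{SW}$, then one of them is closed, by Lemma~\ref{lem:onewall}.
\item Suppose that $v_W\notin P_{SW}$ and $v_S\notin P_{SE}$. Then a site in a lower row than $v$ is outside $P_{SW}$ if it has $x<x(v)$, and outside $P_{SE}$ otherwise. So $v$ is the left end of the bottom row of $V_0$, which contradicts $v\notin Z$.
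\item If $v_W\notin P_{NW}$ and $v_S\notin P_{SW}$, then similarly $v$ is the lower end of the leftmost column of $V_0$, which is again a contradiction.
\item If $v_W\notin P_{NW}$ and $v_S\notin P_{SE}$, then by~\eqref{eq:sandwich} both $\mu x(v)-y(v)$ and its negative are less than $-\rho+3d$, which is impossible.
\end{itemize}
Hence (S2) holds at $v$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shield}]
First sample a configuration $(A,C')$ with parameters $(p,a'p^2)$. Then obtain $C$ from $C'$ by closing each empty site independently with probability
\[
\frac{(a-a')p^2}{1-p-a'p^2}\ge(a-a')p^2.
\]

By Lemma~\ref{lem:AL} with $k=\lfloor m/4\rfloor$, the probability that $A$ is not sparse is at most $p^{-O(1)}(8ekp)^{k/2}=o(p^2)$. Put $\rho_n:=\rho_0+5dn$ for $1\le n\le p^{-25}$. By Lemma~\ref{lem:wall}, with probability $1-o(p^2)$ the configuration $(A,C')$ is walled at every distance $\rho_n$.

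Condition on $(A,C')$, assume that these events hold, and let $V_n$ and $Z_n$ be the sets given by Lemma~\ref{lem:fourwalls} for $\rho=\rho_n$. Closing empty sites cannot create a violation of (S1) or (S2). So if all empty sites of $Z_n$ are closed in the second round, then $V_n$ is a shield for $(A,C)$. This has probability at least $(a-a')^{12}p^{24}$. The sets $Z_n$ are disjoint, so the probability that it happens for no $n$ is at most $\exp(-\Omega(1/p))$. Since $\Diamond(\rho_0)\subset V_n\subset\Diamond(2\rho_0)$ for every $n$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bounds on $\lambda$ were proved in Proposition~\ref{prop:lambda}, and the formula for $q_c(p)$ follows from $(a)$ and $(b)$. Closing empty sites can only make $[A]_C$ smaller. So $(a)$ follows from Proposition~\ref{prop:lower}, and in $(b)$ we may assume that $q=ap^2$, where $a=\lambda+\eps$.

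Suppose that there is a shield $V$ as in Proposition~\ref{prop:shield}. If $\0\in[A]_C\setminus A$, then by Observation~\ref{obs:shield} the origin lies in a component of $\<A\cap V\>$. This component has diameter at most $m/4$, and it contains at least two sites of $A$. Therefore
\[
p\le\theta(p,q)\le p+p^2+O(m^4p^2)=\big(1+o(1)\big)p.
\]

Finally, tile $\Z^2$ by translates of a square of side $\lfloor c\rho_0\rfloor$ that contains the origin. Here $c>0$ is a constant, small enough that all sites within distance $m$ of this square lie in $\Diamond(\rho_0)$. Call a tile good if the corresponding translate of the event in Proposition~\ref{prop:shield} occurs. That event depends only on the sites of $\Diamond(3\rho_0)$, so Lemma~\ref{lem:perc} applies, and almost surely there is no infinite component of bad tiles. By Observation~\ref{obs:shield} and (S1), every component of $[A]_C$ that meets a good tile has diameter at most $m/4$. An infinite component would therefore meet only bad tiles, which is impossible.
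\end{proof}

\section{Further discussion and open problems}\label{sec:open}

\subsection{The critical window}

Bending a staircase requires a positive increase in the intensity, so our argument says nothing about the critical value itself. It also gives no rate of convergence, since Lemma~\ref{lem:speed} does not.

\begin{problem}
Determine the order of $q_c(p)/p^2-\lambda$, and the width of the interval of values of $q$ over which $\theta(p,q)$ falls from $1-\eps$ to $\eps$.
\end{problem}

\subsection{Related two-dimensional models}

In the modified two-neighbour model, a site needs one horizontal and one vertical infected neighbour. A single closed site can then support a healthy line with infection on both sides of it, and the proof of Lemma~\ref{lem:grow} fails. The results of~\cite{GHLS} suggest the following question.

\begin{problem}
For the modified model, does $q_c(p)\,p^{-2}\log(1/p)$ converge to a positive limit?
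\end{problem}

For the Duarte model we expect an explicit answer, on the basis of the following heuristic. The top of a large infected region rises by about $3p$ per column. A closed site at depth $s$ lowers it by $s$ unless both its own column and the next contain a site of $A$ between it and the top. The mean loss per column is therefore about $q\sum_s s(2e^{-ps}-e^{-2ps})\approx7q/(4p^2)$.

\begin{problem}
Is the critical pollution density for the Duarte model $\big(12/7+o(1)\big)p^3$?
\end{problem}

\subsection{Higher dimensions}

For the three-neighbour rules on $\Z^3$ studied in~\cite{GHS}, barriers are surfaces rather than paths. Changes of variable in each coordinate still make sense there, but we do not know what should replace the subadditivity in Lemma~\ref{lem:speed}.

\begin{problem}
Is the transition sharp for polluted three-neighbour bootstrap percolation on $\Z^3$, or for its modified version?
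\end{problem}

\end{document}
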